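\documentclass[12pt]{article}
\usepackage[a4paper,margin=27mm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage{lmodern,microtype,enumitem}
\usepackage[hidelinks]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}\newtheorem{remark}[theorem]{Remark}
\newcommand{\T}{\mathbb T}\newcommand{\R}{\mathbb R}\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\mes}{\operatorname{mes}}\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Spec}{\operatorname{Spec}}\newcommand{\DC}{\operatorname{DC}}
\newcommand{\tr}{\operatorname{tr}}\newcommand{\diag}{\operatorname{diag}}
\newcommand{\sech}{\operatorname{sech}}\newcommand{\id}{\operatorname{id}}
\renewcommand{\Im}{\operatorname{Im}}\renewcommand{\Re}{\operatorname{Re}}
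\newcommand{\eps}{\varepsilon}\newcommand{\vp}{\varphi}
\newcommand{\tH}{\widetilde H}\newcommand{\EE}{\mathcal E}
\newcommand{\TT}{\mathcal T}\newcommand{\MM}{\mathcal M}
\newcommand{\II}{\mathcal I}\newcommand{\WW}{\mathcal W}
\numberwithin{equation}{section}
\title{Anderson localization of phonons in the sliding phase of the Frenkel--Kontorova chain}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}\maketitle

\begin{abstract}
We consider the phonon operator
\[
[H\psi]_n=-\psi_{n+1}-\psi_{n-1}+[2-K\cos(2\pi\bar u_n)]\psi_n
\]
of an incommensurate ground state $(\bar u_n)$ of the standard Frenkel--Kontorova chain. All masses are equal, and the same $K$ determines the ground state and the strength of the potential. Numerical work has supported the view that these phonons are extended below the Aubry transition. We prove that this fails for arbitrarily weak substrates. For every sufficiently small $K>0$ there is a set of mean spacings of positive measure for which the hull function is analytic and, for almost every phase, a nonempty part of the spectrum is pure point with exponentially decaying eigenvectors. It coexists with absolutely continuous spectrum. The same holds for every nonconstant trigonometric polynomial substrate. The proof shows that, without localization, the eigenvalues trapped by a kink would provide an approximate first integral of the standard map that is too accurate to be compatible with the splitting of its separatrices.
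\end{abstract}

\section{Introduction}
Localization for analytic quasi-periodic Schr\"odinger operators is well understood when the coupling can be increased at will; see \cite{SS91,BG00,Bou05} and, for a fixed Diophantine frequency, \cite{CSZ26}. Much less is known when the potential is produced by a nonlinear problem and its size cannot be adjusted separately. The basic example is the phonon equation of the Frenkel--Kontorova (FK) chain.

An equilibrium of this chain with substrate strength $K>0$ solves
\begin{equation}\label{equil}
\bar u_{n+1}+\bar u_{n-1}-2\bar u_n+\frac K{2\pi}f(2\pi\bar u_n)=0,
\end{equation}
where $f=\sin$ in the standard model. Let $\rho$ be irrational. We say that $(K,\rho)$ is in the \emph{sliding phase} if there is a real analytic $h$, with $h'>0$ and $h(\theta+1)=h(\theta)+1$, such that $\bar u_n=h(\theta+n\rho)$ solves \eqref{equil} for all $\theta$. These configurations lie on an invariant graph of the associated twist map and are ground states of mean spacing $\rho$ \cite{AD83,MF94}. The loss of analyticity of the hull function $h$ as $K$ grows is the Aubry transition. The squared frequencies of small vibrations form the spectrum of
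\begin{equation}\label{phonon}
[H(K,\rho,\theta)\psi]_n=-\psi_{n+1}-\psi_{n-1}+\bigl[2-Kf'(2\pi h(\theta+n\rho))\bigr]\psi_n
\end{equation}
on $\ell^2(\Z)$. This spectrum does not depend on $\theta$.

Whether \eqref{phonon} can have localized modes has been studied numerically since the 1990s. The modes were found to be extended below the Aubry transition and critical above it, and no exponential localization was seen \cite{BKB96,KS97,TLH99}. Localized modes were observed after changing the problem, either by making the amplitude of the potential independent of $K$ \cite{KS98} or by replacing the ground state with a metastable one \cite{ZCS05}. Ketoja and Satija \cite{KS98} attribute their absence in the FK model itself to the weakness of the potential.

Two rigorous results are closest to ours. Avila, Khanin and Leguil \cite{AKL20} proved that an analytic invariant curve produces a component of absolutely continuous spectrum. Dong, Liu, You and Yuan \cite{DLYY26} point out that large-coupling theorems do not apply to \eqref{phonon}. They obtain high-frequency localization below the transition by giving the particles quasi-periodic masses that come arbitrarily close to zero. Their paper is the starting point of this one. We show that no mass disorder is needed.

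\begin{theorem}[Localization in the sliding phase]\label{main}
Let $f=\sin$, and let $p/q$ be a reduced fraction with $q\geq5$. There are $K_0,c,C>0$ with the following property. For every $0<K<K_0$ there exist an open interval $\mathcal J_K$ and a set
\[
\mathcal C_K\subset\{\rho:|\rho-p/q|<CK^q\},\qquad \mes\mathcal C_K>0,
\]
of Diophantine numbers such that, for every $\rho\in\mathcal C_K$:
\begin{enumerate}[label=$(\mathrm{\alph*})$]
\item $(K,\rho)$ is in the sliding phase;
\item the spectrum of \eqref{phonon} meets $\mathcal J_K$, and the Lyapunov exponent is at least $cK^{1+q/4}$ on $\mathcal J_K$;
\item for almost every $\theta$, the spectrum of $H(K,\rho,\theta)$ in $\mathcal J_K$ is pure point, and the corresponding eigenvectors decay exponentially.
\end{enumerate}
\end{theorem}

The phenomenon is not special to the cosine substrate. Let $f(x)=\sum_{0<|l|\leq d}\hat f_le^{ilx}$ be a real trigonometric polynomial of degree $d\geq1$, and put
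\begin{equation}\label{mu2}
\mu_2(\omega)=-\sum_{0<|l|\leq d}\frac{l^2|\hat f_l|^2}{1-\cos l\omega}.
\end{equation}
Call a reduced fraction $p/q$ \emph{admissible of order $k$} if $q=kd$ with an integer $k\geq5$, and $\mu_2'(2\pi p/q)\neq0$. Admissible fractions are dense, because $\mu_2'$ has finitely many zeros in a period. For $f=\sin$, every reduced fraction with $q\geq5$ is admissible of order $q$.

\begin{theorem}[Trigonometric polynomial substrates]\label{general}
Let $f$ be as above and let $p/q$ be admissible of order $k$. Then Theorem~\ref{main} holds with $K^q$ and $K^{1+q/4}$ replaced by $K^k$ and $K^{1+k/4}$. The energies in $\mathcal J_K$ equal $4-K^2\mu_2(2\pi p/q)+O(K^3)$.
\end{theorem}

Together with \cite{AKL20}, these theorems give ground states that carry both propagating and localized phonons; see Corollary~\ref{coexist}.

\begin{remark}[Scope]
The spacings in $\mathcal C_K$ belong to invariant curves exponentially close to a separatrix. The theorems say nothing about a spacing fixed in advance, such as the golden mean used in much of the numerical work. They are also consistent with the small-coupling theory. The potential has size $K$, but its strip of analyticity shrinks as $K\to0$.
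\end{remark}

The proof rests on three ideas.

\paragraph{Modes that are narrower than the kink.}
For $\rho$ very close to $p/q$, the ground state consists of long commensurate stretches separated by kinks. A kink has width $1/\eta$, where $\eta=K^{k/2}$, and inside it the local spacing changes by about $\eta$. The lower edge of the phonon band does not respond to this change at first order. The upper edge does: it moves by about $\nu\asymp K^2\eta$. A kink of the appropriate sign therefore traps high-frequency modes, which decay at the rate $\sqrt\nu$. When $k\geq5$ we have $\sqrt\nu\gg\eta$. Tunneling between neighboring kinks is then smaller than any fixed power of their static interaction. Competition between two exponentially small effects also governs the adiabatic spectral transitions of Fedotov and Klopp \cite{FK02}.

\paragraph{Detuning from non-integrability.}
Localization requires different kinks to have different trapped eigenvalues. The differences are exponentially small, and we do not compute them. Instead we regard a smooth function of the trapped eigenvalues as a function on phase space. If it were nearly constant on almost all nearby invariant curves, the splitting of the separatrices would be smaller than a small multiple of itself. The splitting is nonzero by Ushiki's Liouville argument \cite{Ush80}. We choose the distance from the separatrix in terms of the unknown splitting, so no quantitative lower bound for it is required.

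\paragraph{A potential that depends on its frequency.}
Detuning gives a positive Lyapunov exponent through the complex shift of Sorets and Spencer \cite{SS91}. The localization theorem of Bourgain and Goldstein \cite{BG00} cannot then be quoted, because $h$ changes with $\rho$. This obstacle is noted in \cite[Section~5]{DLYY26}. We extend their theorem to potentials that are merely Lipschitz in the frequency.

\medskip
Section~2 fixes the notation and constructs coordinates near the resonance. Section~3 studies the separatrix map and its invariant curves. Section~4 proves positivity of the Lyapunov exponent, and Section~5 proves localization for Lipschitz families. Section~6 combines these results for the FK chain.

\section{Preliminaries and resonant coordinates}
\subsection{Notations and conventions}
\begin{itemize}
\item We fix $f$ and an admissible $p/q$ of order $k$, and put $\omega_0=2\pi p/q$ and $\eta=K^{k/2}$. In Sections~2--4, the constants $c,C>0$ depend only on $f$ and $p/q$, the parameter $K$ is sufficiently small, and $o(1)$ refers to $K\to0$.
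\item After translating $x$, the top harmonic of $f$ is $f_d\sin dx$ with $f_d>0$. The reflection $n\mapsto-n$ changes $\rho$ to $-\rho$, and $\mu_2$ is even. We may therefore assume $\mu_2'(\omega_0)>0$.
\item With $x_n=2\pi\bar u_n$ and $w_n=x_n-x_{n-1}$, solutions of \eqref{equil} are orbits of
\[
F(x,w)=(x+w-Kf(x),\,w-Kf(x)).
\]
This is an area-preserving holomorphic automorphism of $\C^2$. It commutes with $D(x,w)=(x+2\pi,w)$. Choose integers $a,b$ with $ap-bq=1$ and $1\leq a<q$, and set
\begin{equation}\label{GS}
G=D^{-p}F^q,\quad S=D^{-b}F^a,\qquad\text{so that}\qquad F=S^pG^{-b},\quad D=S^qG^{-a}.
\end{equation}
\item For a point $z$ with $F^nz=(x_n,w_n)$, let
\[
[\tH(z)\psi]_n=-\psi_{n+1}-\psi_{n-1}+[2+Kf'(x_n)]\psi_n.
\]
Multiplication by $(-1)^n$ conjugates $\tH$ to $4-H$. We study the bottom of the spectrum of $\tH$. A subscript on an operator denotes its restriction to a finite interval.
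\item Estimates for holomorphic functions are uniform on complex domains, so they may be differentiated on smaller domains.
\item $\DC_\gamma=\{T\in\R:\|lT\|_\T\geq\gamma l^{-2}\text{ for all }l\geq1\}$, where $\T=\R/\Z$ and $\|\cdot\|_\T$ is the distance to $\Z$. Its complement has measure less than $4\gamma$ in each unit interval.
\end{itemize}

\subsection{Reduction to a pendulum and a potential well}
The next lemma describes both the map and the operator near the resonance.

\begin{lemma}[Resonant coordinates]\label{coords}
There is $\beta>0$ such that the following holds for each fixed $Y$ and all small $K$. There are real analytic coordinates $(\vp,y)$, defined for $|\Im\vp|<1$ and $|y|<Y$, in which $x=\vp+O(K)$, $D(\vp,y)=(\vp+2\pi,y)$, $dx\wedge dw=\eta\,d\vp\wedge dy$, and
\begin{equation}\label{pend}
F=(\vp+\omega_0,y)+O(K),\qquad G=\id+\eta X+O(\eta K),\qquad X=(qy,\,-q\beta\sin q\vp).
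\end{equation}
On the same domain there are $D$-invariant real analytic functions $\Phi,W$ with
\begin{gather}
(2+Kf'(x))\Phi-\Phi\circ F-\Phi\circ F^{-1}=W\Phi,\label{PhiW}\\
\Phi=1+O(K),\qquad W=E_0+\nu\bigl(y+O(K^{1/2})\bigr),\label{Wy}
\end{gather}
where $\nu=\mu_2'(\omega_0)K^2\eta$, and $E_0=K^2\mu_2(\omega_0)+O(K^3)$ is a constant.
\end{lemma}
\begin{proof}
\emph{$(1)$ The map.} Let $\mathcal Lg(\vp)=2g(\vp)-g(\vp+\omega)-g(\vp-\omega)$. For $\omega$ in a fixed complex neighborhood of $\omega_0$, this operator is invertible on trigonometric polynomials of mean zero and degree less than $q$. We solve recursively for $\tilde h=\vp+\sum_{1\leq j<k}K^jh_j(\vp,\omega)$, with $h_j$ of degree at most $jd$, so that
\[
-\mathcal L\tilde h+Kf(\tilde h)=K^kr(\vp,\omega)+O(K^{k+1}).
\]
For any function $\tilde h=\vp+\text{periodic}$, the left side is orthogonal to $\partial_\vp\tilde h$. Hence the leading error at each step has mean zero. This makes the recursion solvable, and shows that $r$ has mean zero. The degree of $r$ is at most $q$.

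By induction, the top harmonic of $h_j$ is $c_j\sin jd\vp$, where $(2-2\cos jd\omega)c_j$ is the coefficient of $s^{j-1}$ in
\[
f_d\exp\Bigl(\frac d2\sum_{i<j}c_is^i\Bigr).
\]
So all $c_j$ are positive at $\omega=\omega_0$. The same formula with $j=k$ shows that the top harmonic of $r(\cdot,\omega_0)$ is $\beta\sin q\vp$ with $\beta>0$.

Put $(x,w)=(\tilde h(\vp,\omega),\tilde h(\vp,\omega)-\tilde h(\vp-\omega,\omega))=(\vp,\omega)+O(K)$. In these coordinates,
\begin{equation}\label{Fomega}
F(\vp,\omega)=(\vp+\omega,\omega)-K^kr(\vp,\omega)(1,1)+O(K^{k+1}).
\end{equation}
Write $\omega=\omega_0+\eta\tilde y$. Since $\sum_{j<q}r(\vp+j\omega_0,\omega_0)=q\beta\sin q\vp$, we obtain \eqref{pend} in the coordinates $(\vp,\tilde y)$. The area form is $\eta J_0\,d\vp\wedge d\tilde y$ with $J_0=1+O(K)$. Set $y=\int_0^{\tilde y}J_0(\vp,s)\,ds$. This change of variables is $\id+O(K)$, so it preserves \eqref{pend}.

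\emph{$(2)$ The operator.} In the same way, find $\Phi=1+\sum_{1\leq j<k}K^j\Phi_j(\vp,\omega)$ and $\mu=\sum_{1\leq j<k}K^j\mu_j(\omega)$ with
\[
\mathcal L\Phi+Kf'(\tilde h)\Phi=\mu\Phi+O(K^k).
\]
Here $\Phi_j$ has mean zero and degree at most $jd$, and $\mu_j$ is chosen to cancel the mean at order $j$. We have $\mu_1=0$, $h_1=\mathcal L^{-1}f$ and $\Phi_1=-\mathcal L^{-1}f'$. Thus $\mu_2$ is the mean of $f''h_1+f'\Phi_1$. Integration by parts turns this into the mean of $-2f'\mathcal L^{-1}f'$, which is \eqref{mu2}.

Define $W$ by \eqref{PhiW}. By \eqref{Fomega}, $W=\mu(\omega)+O(K^k)$. Expand $\mu$ at $\omega_0$ and put $E_0=\mu(\omega_0)$. Since $K^k/\nu=O(K^{k/2-2})=O(K^{1/2})$, we get \eqref{Wy}.
\end{proof}

The field $X$ is a pendulum with saddles $(\pm\pi/q,0)$ and saddle exponent $\Omega_0=q\sqrt{q\beta}$. Put $y_*=2\sqrt{\beta/q}$ and fix $Y=y_*+1$. The lower separatrix runs from $(\pi/q,0)$ to $(-\pi/q,0)$. It passes through $z_0=(0,-y_*)$ at time $0$, and at time $s$ its height is $-y_*\sech(\Omega_0s)$.

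By \eqref{pend}, $G$ has a hyperbolic fixed point $z_+=(\pi/q,0)+O(K)$. Since $S=(\vp+2\pi/q,y)+O(K)$ commutes with $G$, the point $z_-=S^{-1}z_+=(-\pi/q,0)+O(K)$ is another one. The assumption $k\geq5$ will be used through
\begin{equation}\label{ratio}
\sqrt\nu/\eta\asymp K^{1-k/4}\geq K^{-1/4}.
\end{equation}

\section{The separatrix map and its invariant curves}
\subsection{Preparations}
We use two classical results. The first is Moser's normal form at a saddle \cite{Mos56}. Its uniformity for analytic area-preserving families close to the identity is due to Fontich and Sim\'o \cite{FS90}. The reason for the uniformity is that the divisors are at least $c\eta$, while the nonlinear terms carry a factor $\eta$.

\begin{proposition}[Uniform normal form]\label{moser}
There are $r_0,C>0$, independent of $K$, and a real analytic area-preserving chart $\mathcal N(\xi,\zeta)=(\vp,y)$ on the complex bidisc $|\xi|,|\zeta|<r_0$, such that $\mathcal N(0)=z_+$, $\|d\mathcal N\|\leq C$, and
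\[
G\mathcal N(\xi,\zeta)=\mathcal N(e^{\eta\Omega}\xi,e^{-\eta\Omega}\zeta).
\]
Here $\Omega=\Omega(\xi\zeta)$ is holomorphic, $|\Omega|\leq C$, and $\Omega(0)=\Omega_0+o(1)$.
\end{proposition}

The second is the analytic KAM theorem. We need only polynomial dependence on the Diophantine constant and Lipschitz dependence on the rotation number.

\begin{proposition}[KAM theorem, \cite{Pos82,Sha00}]\label{kam}
There is an absolute constant $A>100$ with the following property. Let
\[
R(t,J)=(t-\TT_0(J)+R_1(t,J),\,J+R_2(t,J))
\]
be real analytic and exact area-preserving on $|\Im t|<A$, $|J|<A$, with $R_1,R_2$ of period one in $t$. Assume that $|\TT_0'+1|\leq1/2$ and $|R_1|+|R_2|\leq\delta_1\leq\gamma^A$, where $0<\gamma\leq1/100$.

Then for every $T\in\DC_\gamma$ with $|T-\TT_0(0)|\leq1$ there are $1$-periodic functions $t_T(s)-s$ and $J_T(s)$, real analytic on $|\Im s|<20$, such that
\[
R(t_T(s),J_T(s))=(t_T(s-T),J_T(s-T)),\qquad
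|t_T(s)-s|+|J_T(s)-\TT_0^{-1}(T)|\leq\gamma^{-A}\delta_1.
\]
They are Lipschitz in $T$, uniformly for real $s$.
\end{proposition}

\subsection{The return map}
We construct the separatrix map of \cite{Chi79} in time and energy coordinates. Decrease $r_0$ if necessary, put $r_1=r_0/4$, and let $I=\int_0^{\xi\zeta}\Omega$. Regard $\xi\zeta$ and $\Omega$ as functions of $I$, and define
\begin{equation}\label{Zdef}
\begin{aligned}
Z^u(t,I)&=\mathcal N(\xi,\zeta)&&\text{with }\xi=r_1e^{\eta\Omega\cdot(t+j_u)},\\
Z^s(t,I)&=S^{-1}\mathcal N(\xi,\zeta)&&\text{with }\zeta=r_1e^{-\eta\Omega\cdot(t-j_s)}.
\end{aligned}
\end{equation}
The integers $j_u,j_s$ are chosen below. Both maps satisfy
\begin{equation}\label{Zprop}
Z(t+1,I)=GZ(t,I),\qquad d\vp\wedge dy=\eta\,dt\wedge dI.
\end{equation}
The first identity extends them holomorphically to $|\Im t|<c/\eta$, $|I|<c$, as maps into the $(x,w)$-space $\C^2$.

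Replacing $\mathcal N(\xi,\zeta)$ by $\mathcal N(-\xi,-\zeta)$ if necessary, we arrange that both positive half-axes point into $y<0$. For $|j|\leq C/\eta$, the map $G^j$ is $O(K)$-close to the time-$\eta j$ flow of $X$ on a fixed complex neighborhood of the separatrix. We can therefore choose $j_u,j_s=O(1/\eta)$ so that $Z^u(0,0)$ and $Z^s(0,0)$ are both $z_0+o(1)$.

As functions of $(\eta t,I)$ with values in the $(\vp,y)$-plane, both maps are uniformly bounded on a fixed bidisc about the origin and have Jacobian one. By the inverse function theorem, $\Psi=(Z^s)^{-1}Z^u$ is defined on a smaller fixed bidisc. It commutes with $t\mapsto t+1$, so it extends to a domain $|\Im t|\leq2c_0/\eta$, $|I|\leq2c_0$, where $c_0<1$ is independent of $K$. There
\begin{equation}\label{Psi}
Z^u=Z^s\circ\Psi,\qquad \Psi(t,I)=\bigl(t+\tau(I)+u(t,I),\,I+v(t,I)\bigr).
\end{equation}
The functions $u,v$ have period one in $t$, the function $u$ has mean zero, and $\eta|\tau|+\eta|u|+|v|\leq C$. Area preservation reads
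\begin{equation}\label{jac}
(1+u_t)(1+v_I)-v_t(\tau'+u_I)=1.
\end{equation}

For small $I>0$, comparison of the two lines of \eqref{Zdef} gives
\[
SZ^s(t,I)=Z^u(t-T_1(I),I),\qquad T_1(I)=j_u+j_s+\frac{\log(r_1^2/\xi\zeta)}{\eta\Omega}.
\]
Consequently, whenever $I+v$ is small and positive,
\begin{equation}\label{return}
SZ^u=Z^u\circ R,\qquad R(t,I)=\bigl(t+\tau(I)+u-T_1(I+v),\,I+v\bigr).
\end{equation}
The passage time $\TT=T_1-\tau$ satisfies
\begin{equation}\label{twist}
\TT(I)=\frac{\log(1/I)+O(1)}{\eta\Omega(0)},\qquad
\TT'(I)=-\frac{1+O(|I\log I|)}{\eta\Omega(0)I},\qquad\Re I>0.
\end{equation}

\subsection{The size of the splitting}
For $0<r\leq c_0$ put
\[
\sigma(r)=\max\{|v(t,I)|:t\in\R,\ I\in\C,\ |I|\leq r\}.
\]
The upper bound in the next proof follows the method of \cite{FS90}, and the lower bound is the argument of \cite{Ush80}.

\begin{lemma}[Choice of the scale]\label{scale}
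There is $\eps=\eps(K)$ such that $0<\eps\leq e^{-c/\eta}$ and $\sigma(\eps)=\eps^{10}$.
\end{lemma}
\begin{proof}
\emph{$(1)$ Exactness.} We have $F^*(w\,dx)-w\,dx=d\mathcal S_1$ with a $D$-invariant function $\mathcal S_1$, because $f$ has mean zero. Hence $G^*(w\,dx)-w\,dx=d\mathcal S$, where $\mathcal S=\sum_{j<q}\mathcal S_1\circ F^j$. The points $z_\pm$ lie on the same periodic orbit modulo $D$, so $\mathcal S(z_+)=\mathcal S(z_-)$.

By \eqref{Zprop}, $(Z^u)^*(w\,dx)=\eta^2I\,dt+dg^u$ for some function $g^u$, and
\[
g^u(t+1,I)-g^u(t,I)-\mathcal S(Z^u(t,I))
\]
has zero differential. Taking $I=0$ and $t\to-\infty$ shows that it equals $-\mathcal S(z_+)$. The corresponding constant for $Z^s$ is $-\mathcal S(z_-)$. Thus $g^s\circ\Psi-g^u$ is periodic in $t$, and its differential is $\eta^2(I\,dt-\Psi^*(I\,dt))$. So $\Psi$ is exact, and hence so is $R$.

\emph{$(2)$ Upper bound.} The functions $\eta u$ and $v$ are periodic and bounded in a strip of width $c_0/\eta$. Therefore $u_t$ and $v-\int_0^1v\,dt$ are $O(e^{-c/\eta})$ for real $t$. Exactness gives $\int_0^1(I+v)(1+u_t)\,dt=I$, that is, $\int v\,dt=-\int vu_t\,dt$. By analyticity this also holds for complex $I$. Hence $\sigma(c_0)\leq e^{-c/\eta}$.

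\emph{$(3)$ Lower bound.} Suppose that $v(\cdot,0)$ and $v_I(\cdot,0)$ both vanish identically. Then $u(\cdot,0)=0$ by \eqref{jac}, so $Z^u(t,0)=Z^s(t+\tau(0),0)$. By \eqref{Zdef},
\[
Z^u(t,0)=U^u(e^{\eta\Omega(0)t}),\qquad Z^s(t,0)=U^s(e^{-\eta\Omega(0)t}),
\]
where $U^u,U^s$ are nonconstant and holomorphic near $0$. Iterating the entire maps $G$ and $G^{-1}$ extends them to entire maps $\C\to\C^2$. We obtain $U^u(\xi)=U^s(c'/\xi)$ for a constant $c'>0$. Then $U^u$ is bounded, which contradicts Liouville's theorem.

Cauchy's estimate now gives $\sigma(r)\geq c_Kr$ for some $c_K>0$. Thus $\sigma(r)>r^{10}$ for small $r$, while $\sigma(c_0)<c_0^{10}$. By continuity there is $\eps$ with $\eps^{10}=\sigma(\eps)\leq\sigma(c_0)$.
\end{proof}

From now on $\Lambda=\log(1/\eps)$, so that $\Lambda\geq c/\eta$. We write $P\preceq Q$ if $P\leq\eps^{-o(1)}Q$. In particular, every fixed power of $\Lambda$ or of $1/K$ is $\preceq1$.

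Apply the three-circles theorem in $I$, and then the three-lines theorem in $t$. Since $\eps/c_0\to0$ and $c_0/\eta\to\infty$, we get $|v|\preceq\eps^{10}$ for $|\Im t|\leq2A$ and $|I|\leq4\eps$. Cauchy's estimate and \eqref{jac} then give
\begin{equation}\label{uvsmall}
|v|\preceq\eps^{10},\qquad|u|+|v_I|\preceq\eps^9\qquad(|\Im t|\leq A,\ |I|\leq2\eps).
\end{equation}

\begin{lemma}[Orbits through a kink]\label{orbit}
Let $z=Z^u(t,I)$ with $|t|\leq12$ and $|I|\leq2\eps$, and let $j_*=\TT(\eps/4)/2$. In the coordinates $(\vp,y)$,
\begin{equation}\label{tails}
|G^{-j}z-z_+|+|SG^jz-z_+|\leq Ce^{-c\eta j},\qquad0\leq j\leq j_*.
\end{equation}
If $t$ and $I$ are real, then
\begin{equation}\label{profile}
y(F^nz)=-y_*\sech(\Omega_0\eta n/q)+o(1)\quad(|n|\leq qj_*),\qquad
\partial_Iy(z)=-\frac1{qy_*}+o(1).
\end{equation}
\end{lemma}
\begin{proof}
For $j\leq C/\eta$ the orbit follows the separatrix. For larger $j$, the normal coordinates of $G^{-j}z$ satisfy
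\[
|\xi|\leq Ce^{-\eta\Omega(0)j},\qquad|\zeta|\leq C\eps e^{\eta\Omega(0)j}\leq Ce^{-\eta\Omega(0)j},
\]
where the last inequality uses $j\leq j_*$ and \eqref{twist}. By \eqref{Psi} and \eqref{uvsmall}, the same bounds hold for $SG^jz$ with $\xi$ and $\zeta$ exchanged. This proves \eqref{tails}. The first formula in \eqref{profile} follows, since fewer than $q$ applications of $F$ change $y$ by $O(K)$.

By \eqref{pend}, \eqref{Zprop} and Cauchy's estimate, $\eta^{-1}\partial_tZ^u=X(z_0)+o(1)=(-qy_*,0)+o(1)$. The Jacobian identity in \eqref{Zprop} gives the second formula.
\end{proof}

\subsection{Invariant curves and hull functions}\label{curves}
By \eqref{twist} we can choose eleven integers $n_0,\dots,n_{10}$ such that the points $\TT^{-1}(n_i)$ lie in $[\eps/2,\eps]$ and are $c\eps$-separated. Near each of them substitute $I=\TT^{-1}(n_i)(1+\eta\Omega(0)J)$. By \eqref{twist} and \eqref{uvsmall}, the map $R$ satisfies the hypotheses of Proposition~\ref{kam} with $\delta_1\preceq\eps^9$, both for $\gamma=1/100$ and for $\gamma=\eps^{1/A}$.

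We obtain twenty-two Lipschitz families of $R$-invariant curves $(t_T(s),I_T(s))$, indexed by $T\in\DC_\gamma\cap[n_i-1,n_i+1]$. We call them the \emph{KAM families}. For $|\Im s|<20$ they satisfy
\begin{equation}\label{kamest}
|t_T(s)-s|\preceq\eps^8,\qquad
|I_T(s)-\TT^{-1}(T)|\preceq
\begin{cases}\eps^{10},&\gamma=1/100,\\ \eps^9,&\gamma=\eps^{1/A}.\end{cases}
\end{equation}
In all cases $T\asymp\Lambda/\eta$. Put $\Gamma_T(s)=Z^u(t_T(s),I_T(s))$. By \eqref{Zprop} and \eqref{return},
\begin{equation}\label{Gamma}
G\Gamma_T(s)=\Gamma_T(s+1),\qquad S\Gamma_T(s)=\Gamma_T(s-T).
\end{equation}

\begin{lemma}[Analytic hull]\label{hull}
For a curve in a KAM family, set
\[
\rho=\frac{pT+b}{qT+a},\qquad 2\pi h(\theta)=x\bigl(\Gamma_T(-(qT+a)\theta)\bigr).
\]
Then $0<p/q-\rho<CK^k$, and $(K,\rho)$ is in the sliding phase with hull function $h$.
\end{lemma}
\begin{proof}
We have $p/q-\rho=1/(q(qT+a))\leq C\eta^2$, and $\rho$ is irrational. By \eqref{GS} and \eqref{Gamma},
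\[
F\Gamma_T(s)=\Gamma_T(s-pT-b),\qquad D\Gamma_T(s)=\Gamma_T(s-qT-a).
\]
Hence $h$ is analytic, $h(\theta+1)=h(\theta)+1$, and $h(\theta+n\rho)$ solves \eqref{equil}.

Suppose $\Gamma_T(s_1)=\Gamma_T(s_2)$ with $s_1,s_2$ real. Applying $F^nD^l$ and using the density of $\rho\Z+\Z$, we find that $s_1-s_2$ is a period of $\Gamma_T$. As $h$ is unbounded, $s_1=s_2$. Thus $\Gamma_T(\R)$ projects to an essential invariant Jordan curve of the twist map $F$ on the cylinder. By Birkhoff's theorem \cite{MF94} this curve is a graph, so $h$ is strictly increasing.

Finally, $h'(\theta+n\rho)\geq0$ solves $H\psi=0$. A zero at one site would force zeros at both neighbors, and then everywhere. As in \cite[Section~5]{DLYY26}, we conclude that $h'>0$.
\end{proof}

\section{Positivity of the Lyapunov exponent}
\subsection{The modes trapped by a kink}
Put
\[
m=\lceil K^{1/8}\Lambda/\eta\rceil,\qquad\WW=[-qm,qm+a-1]\cap\Z.
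\]
By \eqref{ratio},
\begin{equation}\label{mscales}
\eta m=o(\Lambda),\qquad m=o(j_*),\qquad\sqrt\nu\,m\geq cK^{-1/8}\Lambda.
\end{equation}
So the window $\WW$ is short compared with the distance between kinks, and long compared with the decay length of a trapped mode. Write $\hat E=(E-E_0)/\nu$ for the rescaled energy. For real $|t|\leq3$ and $|I|\leq2\eps$, let $E_1<E_2<\cdots$ be the eigenvalues of $\tH_\WW(Z^u(t,I))$. They are simple, and hence smooth in $(t,I)$.

\begin{lemma}[Trapped modes]\label{trapped}
There is a constant $0<\delta<y_*/10$ such that the following holds for small $K$.
\begin{enumerate}[label=$(\mathrm{\roman*})$]
\item $-y_*-\delta\leq\hat E_1\leq-y_*+\delta/2$.
\item If $\hat E_j\leq-y_*+2\delta$, the corresponding unit eigenvector is at most $\eps^{100}$ at both ends of $\WW$.
\item If $\hat E_j\leq-y_*+2\delta$, then $\partial_I\hat E_j\leq-1/(2qy_*)$.
\end{enumerate}
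\end{lemma}
\begin{proof}
Let $\Phi_n,W_n,y_n$ be the values of $\Phi,W,y$ at $F^nZ^u(t,I)$. Write $\nabla g_n=g_{n+1}-g_n$. For a finitely supported real sequence $\psi_n=\Phi_ng_n$, equation \eqref{PhiW} gives
\begin{equation}\label{form}
\langle\tH\psi,\psi\rangle=\sum_n\Phi_n\Phi_{n+1}|\nabla g_n|^2+\sum_nW_n\Phi_n^2g_n^2.
\end{equation}
By \eqref{Wy} and \eqref{profile},
\[
(W_n-E_0)/\nu=-y_*\sech(\Omega_0\eta n/q)+o(1),\qquad n\in\WW.
\]
This gives the lower bound in (i). For the upper bound, take for $g$ a tent function of width $c\sqrt\delta/\eta$. Its kinetic energy is $O(\eta^2/\delta)=o(\nu)$ times its squared norm.

Next let $\psi=\Phi g$ be a unit eigenvector with eigenvalue $E$ and $\hat E\leq-y_*+2\delta$, extended by zero. Put $n_\delta=C\sqrt\delta/\eta$, with $C$ independent of $\delta$ and so large that $W_n-E\geq\delta\nu$ for $n\in\WW$, $|n|\geq n_\delta$. We use the Agmon weight
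\[
\varrho_n=\exp\bigl(\tfrac1{10}\sqrt{\delta\nu}\,(|n|-n_\delta)_+\bigr).
\]
Testing the eigenvalue equation against $\Phi\varrho^2g$ gives
\[
\sum\Phi_n\Phi_{n+1}|\nabla(\varrho g)_n|^2+\sum(W_n-E)\Phi_n^2\varrho_n^2g_n^2
=\sum\Phi_n\Phi_{n+1}|\nabla\varrho_n|^2g_ng_{n+1}.
\]
The right side is at most $\frac1{10}\delta\nu\sum\varrho_n^2g_n^2$. For $|n|<n_\delta$ we have $\varrho_n=1$ and $|W_n-E|\leq C\nu$. Therefore
\begin{equation}\label{agmon}
\sum_n\varrho_n^2\bigl(g_n^2+\nu^{-1}|\nabla g_n|^2\bigr)\leq C_\delta.
\end{equation}
With \eqref{mscales}, this proves (ii).

For (iii), first-order perturbation theory applied to \eqref{form} yields
\[
\partial_IE=\sum(\partial_IW_n)\psi_n^2+\sum\partial_I(\Phi_n\Phi_{n+1})|\nabla g_n|^2+\sum(W_n-E)\,\partial_I(\Phi_n^2)\,g_n^2.
\]
By \eqref{pend}, the derivative of $F^nZ^u(t,I)$ in $I$ is $O(e^{C\eta|n|})$ in the coordinates $(\vp,y)$. By \eqref{ratio}, $e^{C\eta|n|}\leq C\varrho_n$. Hence \eqref{Wy} gives
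\[
|\partial_Iy_n|\leq C\varrho_n,\qquad|\partial_I\Phi_n|\leq CK\varrho_n,\qquad|\nu^{-1}\partial_IW_n-\partial_Iy_n|\leq CK^{1/2}\varrho_n.
\]
Using \eqref{agmon} and $|W_n-E|\leq C\nu$, we get $\partial_I\hat E=\sum(\partial_Iy_n)\psi_n^2+o(1)$.

On $|n|>2n_\delta$ the weight $\varrho_n$ tends to infinity uniformly, by \eqref{ratio}. These sites therefore contribute $o(1)$, both to this sum and to $\sum\psi_n^2$. For $|n|\leq2n_\delta$, the differential of $F^n$ is $\id+O(\sqrt\delta)+O(K)$. So \eqref{profile} gives
\[
\partial_I\hat E=-\frac1{qy_*}+O(\sqrt\delta)+o(1).
\]
Fixing $\delta$ sufficiently small proves (iii).
\end{proof}

To avoid estimating the gaps between the eigenvalues, we combine them in a smooth trace. Fix $\chi\in C_c^\infty(\R)$ such that $\chi'=1$ on $[-y_*-\delta,-y_*+\delta/2]$, $\chi'\geq0$ on $[-y_*-\delta,\infty)$, and $\chi=0$ on $[-y_*+\delta,\infty)$. Define
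\[
\EE(t,I)=\sum_j\chi(\hat E_j(t,I)).
\]
Then, for every fixed $l$,
\begin{equation}\label{Eprop}
\partial_I\EE\leq-c,\qquad\|\EE\|_{C^l}\preceq1\qquad(|t|\leq3,\ |I|\leq2\eps).
\end{equation}
The first bound follows from Lemma~\ref{trapped}. For the second, \eqref{pend} shows that the derivatives of order at most $l$ of the matrix $\hat H=(\tH_\WW-E_0)/\nu$ are bounded by $C_l\nu^{-1}e^{C_l\eta m}\preceq1$. Its dimension is also $\preceq1$. Write $\chi(\hat H)$ as a Fourier integral of the unitary matrices $e^{is\hat H}$, and differentiate with Duhamel's formula.

\subsection{The trapped eigenvalues are not conserved}
Call a curve in a KAM family \emph{flat} if the oscillation of $s\mapsto\EE(t_T(s),I_T(s))$ on $[-2,2]$ is at most $\eps^{20}$.

\begin{proposition}[Detuning]\label{detune}
In at least one KAM family, the set of $T$ for which the curve is not flat has positive measure.
\end{proposition}
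\begin{proof}
Suppose that almost every curve in each family is flat. We use the following consequence of Taylor's formula and Lagrange interpolation. If $\bar I_0,\dots,\bar I_{10}\in[0,2\eps]$ are $c\eps$-separated, then
\begin{equation}\label{interp}
\sup_{|I|\leq2\eps}|g(I)|\leq C\max_i|g(\bar I_i)|+C\eps^{11}\sup_{|I|\leq2\eps}|g^{(11)}(I)|.
\end{equation}
It holds for smooth functions on the real interval and for holomorphic functions on the disc.

\emph{Step 1: curves far from resonance.}
For each $i$ choose a flat curve in the family with $\gamma=1/100$ and $|T-n_i|\leq1$. Let $\bar I_i=\TT^{-1}(T)$. By \eqref{kamest} and \eqref{Eprop},
\[
|\EE(t,\bar I_i)-\EE(0,\bar I_i)|\preceq\eps^{10},\qquad|t|\leq3/2.
\]
By \eqref{interp}, the same bound holds with any real $|I|\leq2\eps$ in place of $\bar I_i$. The Landau--Kolmogorov inequality in $t$, together with \eqref{Eprop}, gives $|\partial_t\EE|\preceq\eps^{10(1-1/l)}$ for every fixed $l$. Since $l$ is arbitrary,
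\begin{equation}\label{Et}
|\partial_t\EE(t,I)|\preceq\eps^{10},\qquad|t|\leq3/2,\quad|I|\leq2\eps.
\end{equation}

\emph{Step 2: curves close to resonance.}
Now take $\gamma=\eps^{1/A}$. The set $\DC_\gamma\cap[n_i-8\gamma,n_i+8\gamma]$ has positive measure, so it contains the parameter $T$ of a flat curve. Let $\bar I_i'=\TT^{-1}(T)$. For $|s|\leq1$ put $s'=s-T+n_i$. Invariance under $R$ and periodicity give
\[
I_T(s')-I_T(s)=v(t_T(s),I_T(s)),\qquad|t_T(s')-t_T(s)|\leq C\gamma.
\]
The values of $\EE$ at the two points differ by at most $\eps^{20}$. Since $|\partial_I\EE|\geq c$, estimate \eqref{Et} implies
\[
|v(t_T(s),I_T(s))|\preceq\gamma\eps^{10}.
\]
Replacing $I_T(s)$ by $\bar I_i'$ changes $v$ by $\preceq\eps^{18}$, by \eqref{uvsmall} and \eqref{kamest}. Moreover, $t_T(s)$ covers a full period. Hence $|v(t,\bar I_i')|\preceq\gamma\eps^{10}$ for all real $t$ and all $i$.

The function $v(t,\cdot)$ is holomorphic and bounded on $|I|\leq2c_0$. Applying \eqref{interp} on the disc, we obtain
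\[
\eps^{10}=\sigma(\eps)\preceq\eps^{10+1/A}+\eps^{11}.
\]
This is impossible for small $K$.
\end{proof}

\begin{corollary}\label{interval}
There are a set $\mathcal K$ of positive measure of parameters in one KAM family, and an open interval $\II\subset\{E:-2y_*\leq\hat E\leq-y_*/2\}$, such that for all $T\in\mathcal K$,
\begin{equation}\label{nonres}
\Spec\tH(\Gamma_T(0))\cap\II\neq\emptyset,\qquad
\dist\bigl(\II,\Spec\tH_\WW(\Gamma_T(0))\bigr)\geq\eps^{22}.
\end{equation}
\end{corollary}
\begin{proof}
Let $T_0$ be a density point of the set in Proposition~\ref{detune} that belongs to this set. There are $\preceq1$ eigenvalues, and $\chi$ is Lipschitz. So, as $s$ runs over $[-2,2]$, some eigenvalue of $\tH_\WW(\Gamma_{T_0}(s))$ sweeps out an interval of length $\eps^{21}$ in $\{\hat E\leq-y_*+\delta\}$. Choose a point $E_*$ of that interval at distance at least $4\eps^{22}$ from $\Spec\tH_\WW(\Gamma_{T_0}(0))$. Suppose it is attained at $s=s_*$, and let $\II=(E_*-\eps^{22},E_*+\eps^{22})$.

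Let $\mathcal K$ consist of the parameters of the family that are sufficiently close to $T_0$. By continuity, the second condition in \eqref{nonres} holds on $\mathcal K$, and $\tH_\WW(\Gamma_T(s_*))$ has an eigenvalue within $\eps^{23}$ of $E_*$. By Lemma~\ref{trapped}(ii), its eigenvector is an approximate eigenvector on $\Z$ with error at most $2\eps^{100}$. The spectrum of $\tH(\Gamma_T(s))$ does not depend on the real number $s$, so the first condition follows.
\end{proof}

\subsection{The complex shift}
By Lemma~\ref{hull}, $\tH(\Gamma_T(s))$ is an analytic quasi-periodic operator. Let $L(E,\varsigma)$ be its Lyapunov exponent along the line $\Im s=\varsigma$, and write $L(E)=L(E,0)$. By subharmonicity, $L(E,\varsigma)$ is convex in $\varsigma$.

\begin{proposition}[Positive Lyapunov exponent]\label{positive}
For $T\in\mathcal K$ and $E\in\II$ we have $L(E)\geq c\sqrt\nu$.
\end{proposition}
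\begin{proof}
Write $\Gamma=\Gamma_T$. Throughout the proof, $s$ is complex and $|s|\leq11$.

\emph{Step 1: the stretches between kinks.}
Let $M(z)$ be the transfer matrix of $\tH(z)-E$ over the sites $0,\dots,q-1$. The operator $\tH(z_+)$ is $q$-periodic, and
\[
\tr M(z_+)-2=\prod_{i=1}^q(E_i^{\rm per}-E),
\]
where the $E_i^{\rm per}$ are its periodic eigenvalues. The lowest one is the bottom of its spectrum. By \eqref{form} and \eqref{Wy}, it is at least $E_0-o(\nu)$. The others are at least $c$, as they are for $K=0$. Thus $\tr M(z_+)\geq2+c\nu$, and $M(z_+)$ has eigenvalues $e^{\pm\kappa}$ with
\[
c\sqrt\nu\leq\kappa=o(1).
\]
We write all matrices in a unit eigenbasis $e_1,e_2$ of $M(z_+)$, where $e_1$ is expanding. Its condition number is $O(1/\kappa)$.

Let $j_0=\lceil C\eta^{-1}\log(1/K)\rceil$ with $C$ large. By \eqref{tails}, the distances from $M(G^{-j}\Gamma(s))$ and $M(SG^j\Gamma(s))$ to $M(z_+)$, summed over $j_0\leq j\leq j_*$, are less than $10^{-3}$. Call a product $B$ of $\ell$ consecutive matrices from one of these two sequences a \emph{barrier of length $\ell$}. It satisfies
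\[
\|B-\diag(e^{\kappa\ell},e^{-\kappa\ell})\|\leq e^{\kappa\ell}/100.
\]
Since $\det B=1$,
\[
B=B_{11}\mathbf r\mathbf l^{\mathsf T}+B_{11}^{-1}e_2e_2^{\mathsf T},\qquad|B_{11}|\asymp e^{\kappa\ell}.
\]
Here $\mathbf r$ and $\mathbf l$ have first coordinate $1$ and second coordinate at most $1/50$ in modulus. If the lengths of two barriers $B,B'$ differ by at most $2$, then for any matrix $N$,
\begin{equation}\label{rankone}
B'NB=\alpha\,\mathbf r'\mathbf l^{\mathsf T}+O(\|N\|),\qquad
\alpha=(B'NB)_{11}=B_{11}'B_{11}\,\mathbf l'^{\mathsf T}N\mathbf r.
\end{equation}

Let $\MM(s;j_1,j_2)$ be the transfer matrix of $\tH(\Gamma(s))-E$ over the sites from $-qj_1$ to $qj_2+a-1$. For $j_0\leq j_1,j_2\leq j_*$, it is the core $\MM(s;j_0,j_0)$ placed between two barriers. The core has norm at most $Q=e^{Cj_0}$. From $\Lambda\geq c/\eta$ and \eqref{mscales},
\begin{equation}\label{hier}
j_0=o(m),\qquad\Lambda+\log Q=O(\Lambda\log(1/K))=o(\kappa m),\qquad m=o(T).
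\end{equation}

\emph{Step 2: a lower bound at one point.}
The matrix $N=\MM(0;m,m)$ is the transfer matrix across $\WW$. Consider the solution with data $e_1$ at the left end. Its data have norm at least $\frac12e^{\kappa(m-j_0)}$ after the first barrier, and at most $\|N\|$ at the right end. Restrict this solution to $\WW$ and use \eqref{nonres}. We get
\[
\eps^{22}e^{\kappa(m-j_0)}\leq C\kappa^{-1}(1+\|N\|).
\]
By \eqref{hier}, $\|N\|\geq e^{\kappa m/2}$ and $Q=o(\|N\|)$. So \eqref{rankone} gives $N=\alpha(\mathbf r'\mathbf l^{\mathsf T}+o(1))$ with $|\alpha|\geq1$.

Now take $j_1=\lfloor T/2\rfloor$ and $j_2\in\{j_1,j_1+1,j_1+2\}$. These numbers are at most $j_*$, by \eqref{twist}. The matrix $\MM(0;j_1,j_2)$ is $N$ placed between two further barriers. The formula for the first entry in \eqref{rankone}, together with \eqref{hier}, gives
\begin{equation}\label{twosided}
|\MM_{11}(0;j_1,j_2)|\geq e^{(1-o(1))\kappa T},\qquad
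\sup_{|s|\leq11}\|\MM(s;j_1,j_2)\|\leq e^{(1+o(1))\kappa T}.
\end{equation}

\emph{Step 3: a lower bound on a complex line.}
By \eqref{twosided} and Cartan's minimum modulus theorem \cite[Chapter~I, Theorem~11]{Lev64},
\begin{equation}\label{cartan}
|\MM_{11}(s;j_1,j_2)|\geq e^{(1-o(1))\kappa T}
\end{equation}
for $|s|\leq2$, outside discs whose radii sum to at most $10^{-3}$. Hence there is $\varsigma\in(1/4,1/2)$ such that \eqref{cartan} holds on the whole segment $[0,1]+i\varsigma$, for all three values of $j_2$. On this segment apply \eqref{rankone} with the core in the middle. The error $O(Q)$ is negligible. Thus $\MM(s;j_1,j_2)$ preserves the cone $\{|\mathbf x_2|\leq|\mathbf x_1|\}$ and multiplies the first coordinate of its vectors by at least $e^{(1-o(1))\kappa T}$ in modulus.

The block starts at the point $\Gamma(s-j_1)$. Modulo $D$, it ends at
\[
S\Gamma(s+j_2)=\Gamma(s'-j_1),\qquad s'=s+j_1+j_2-T.
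\]
If $\Re s\in[0,1)$, one of the three values of $j_2$ gives $\Re s'\in[0,1)$. The forward orbit is therefore a concatenation of such blocks, each with $qT+O(1)$ sites. Every orbit on the line $\Im s=\varsigma$ passes through such a starting point. It follows that $L(E,\varsigma)\geq(1-o(1))\kappa/q$.

The same decomposition and \eqref{twosided} give $L(E,2\varsigma)\leq(1+o(1))\kappa/q$. By convexity,
\[
L(E)\geq2L(E,\varsigma)-L(E,2\varsigma)\geq(1-o(1))\kappa/q\geq c\sqrt\nu.\qedhere
\]
\end{proof}

\section{Exponential decay of generalized eigenvectors}
This section does not use the FK structure, and its constants may depend on all the data below. Let $\mathcal C$ be a compact subset of some $\DC_\gamma$. For $\rho\in\mathcal C$, let $V_\rho$ be real analytic and $1$-periodic. Assume that the $V_\rho$ are uniformly bounded on a common complex strip and that
\[
\sup_\T|V_\rho-V_{\rho'}|\leq C|\rho-\rho'|.
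\]
Let $\mathcal H(\rho,\theta)$ be the operator $-\psi_{n+1}-\psi_{n-1}+V_\rho(\theta+n\rho)\psi_n$. Assume that its Lyapunov exponent is at least $L_0>0$ on a bounded open interval $\II$, for all $\rho\in\mathcal C$.

\subsection{Preparations}
We recall three consequences of the large deviation theorem. There are $0<\alpha<1$ and $C_1>1$ such that the following hold for $\rho\in\mathcal C$, $E\in\II$ and large $N$.
\begin{enumerate}[label=$(\mathrm{\alph*})$]
\item If $\Delta\subset\Z$ is an interval with $N$ sites and $(\log N)^{1/\alpha}\leq\ell\leq N$, then
\[
\mes\{\theta:\dist(E,\Spec\mathcal H_\Delta(\rho,\theta))<e^{-\ell}\}\leq\exp(-\ell^\alpha).
\]
\item If $\Delta$ has $N$ sites and $\dist(E,\Spec\mathcal H_\Delta(\rho,\theta))\geq\exp(-N^\alpha)$, then
\[
|(\mathcal H_\Delta(\rho,\theta)-E)^{-1}(i,j)|\leq e^{-L_0|i-j|/2},\qquad|i-j|\geq N/10.
\]
\item Suppose that $\mathcal H(\rho,\theta)\psi=E\psi$ has a nonzero polynomially bounded solution. Then, for all $N\geq N(\psi)$, there is $j\in[N,N^{C_1}]$ with $\dist(E,\Spec\mathcal H_{[-j,j]}(\rho,\theta))\leq e^{-cN}$.
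\end{enumerate}
Statements (a) and (b) are the Wegner estimate and the spectral form of the large deviation theorem in \cite[Section~2]{GSV16}. Statement (c) is the first step of the localization proof in \cite{BG00} and \cite[Chapter~10]{Bou05}. It comes from choosing $j$ so that the boxes around $\pm j$ are both good, and it involves no exclusion of frequencies. The constants depend on the potential only through the strip and the bound on it, so they are uniform in $\rho$.

\subsection{Localization for a Lipschitz family}
\begin{proposition}\label{localization}
For almost every $(\rho,\theta)\in\mathcal C\times\T$, the spectrum of $\mathcal H(\rho,\theta)$ in $\II$ is pure point, with exponentially decaying eigenvectors.
\end{proposition}
\begin{proof}
The usual exclusion of double resonances needs a semi-algebraic description in $\rho$, which we do not have. We first discard the energies at which eigenvalues move too slowly with the phase; compare \cite{GS11,HSY26}. We then use the steepness of $\rho\mapsto\theta+n\rho$ at two successive scales. Put $N_1=\exp((\log N)^{2/\alpha})$.

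\emph{Step 1: irregular energies.}
For $r\in\{N_1^{-1},N_1^{-2}\}$ let
\[
X(E,\rho,r)=\{\theta'\in\T:\dist(E,\Spec\mathcal H_{[-N,N]}(\rho,\theta'))\leq N^{C_1+1}r\}.
\]
Call $E$ \emph{regular for $\rho$} if $\mes X(E,\rho,r)\leq N_1^{1/4}r$ for both values of $r$.

Fix $\rho$. Replace $V_\rho$ by its Fourier truncation of degree $N^2$ and double the threshold. This gives a set $\widetilde X\supset X$, described semi-algebraically in $(E,\cos2\pi\theta',\sin2\pi\theta')$ with degree at most $N^C$. For each $E$ it has at most $N^C$ components. So, if $E$ is irregular, then for one of the two values of $r$ the set $\widetilde X$ contains an arc of length $N^{-C}N_1^{1/4}r$.

By quantifier elimination \cite[Chapter~9]{Bou05}, the energies with this last property form at most $N^C$ intervals. Since $\int\mes\widetilde X\,dE\leq N^Cr$, their total length is at most $N^CN_1^{-1/4}$. Apply (a) with $e^{-\ell}=N_1^{-1/5}$ at one point of $\II$ in each interval that meets $\II$. We find that the set of $\theta$ for which some $\mathcal H_{[-j,j]}(\rho,\theta)$, $N\leq j\leq N^{C_1}$, has an irregular eigenvalue in $\II$ has measure at most
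\begin{equation}\label{irregular}
N^C\exp(-c(\log N)^2).
\end{equation}

\emph{Step 2: resonances at regular energies.}
Fix $\theta$, an integer $j\in[N,N^{C_1}]$, and $n$ with $N_1\leq|n|\leq2N_1$. Let $E(\rho)$ be one of the ordered eigenvalues of $\mathcal H_{[-j,j]}(\rho,\theta)$. It is Lipschitz with constant $CN^{C_1}$. Let $\mathcal B$ be the set of $\rho\in\mathcal C$ for which $E(\rho)$ is regular and
\[
\dist\bigl(E(\rho),\Spec\mathcal H_{[-N,N]}(\rho,\theta+n\rho)\bigr)\leq2\exp(-N^\alpha).
\]

Let $\rho_0\in\mathcal B$, and let $r$ be one of the two scales. Suppose that a real number $\rho'$ is within $r/N_1$ of $\mathcal B\cap[\rho_0-r,\rho_0+r]$. The Lipschitz bounds in the frequency and in the phase show that
\[
\theta+n\rho'\in X(E(\rho_0),\rho_0,r).
\]
On the relevant interval, $\rho'\mapsto\theta+n\rho'$ covers $\T$ a bounded number of times. These $\rho'$ therefore form a set of measure at most $CN_1^{1/4}r/N_1$. Taking a maximal separated subset, we can cover $\mathcal B\cap[\rho_0-r,\rho_0+r]$ by $CN_1^{1/4}$ intervals of radius $r/N_1$ with centers in $\mathcal B$.

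Start with a cover of $\mathcal B$ by $CN_1$ intervals of radius $N_1^{-1}$ centered in $\mathcal B$, and refine it twice. The result has $CN_1^{3/2}$ intervals of radius $N_1^{-3}$. Thus $\mes\mathcal B\leq CN_1^{-3/2}$. Summing over $n$, $j$ and the eigenvalues, we exclude a set of $\rho$ of measure at most
\begin{equation}\label{resonant}
N^CN_1^{-1/2}.
\end{equation}

\emph{Step 3: decay.}
Both \eqref{irregular} and \eqref{resonant} are summable in $N$. By Fubini's theorem and Borel--Cantelli, almost every $(\rho,\theta)$ avoids both exceptional sets for all large $N$.

Fix such a pair, and let $\psi$ be a nonzero polynomially bounded solution at an energy $E\in\II$. By (c), $E$ is within $e^{-cN}$ of an eigenvalue of some $\mathcal H_{[-j,j]}$. For large $N$ this eigenvalue lies in $\II$, and so it is regular. By Step~2, statement (b) applies at the energy $E$ to every box $[n-N,n+N]$ with $N_1\leq|n|\leq2N_1$. The Poisson formula gives
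\[
|\psi_n|\leq2e^{-L_0N/2}\max\{|\psi_{n-N-1}|,|\psi_{n+N+1}|\},\qquad N_1\leq|n|\leq2N_1.
\]
Iterating $\lfloor N_1/(5N)\rfloor$ times and using the polynomial bound, we obtain $|\psi_n|\leq e^{-c|n|}$ for $5N_1/4\leq|n|\leq7N_1/4$. As $N$ varies, these ranges cover all large $|n|$. By Schnol's theorem, the spectral measures are carried by energies with a polynomially bounded solution. The proposition follows.
\end{proof}

\section{Application to the Frenkel--Kontorova chain}
\begin{proof}[Proof of Theorems~\ref{main} and~\ref{general}]
Fix a small $K$, and take $\mathcal K$ and $\II$ from Corollary~\ref{interval}. The map $T\mapsto\rho$ in Lemma~\ref{hull} is a diffeomorphism onto its image, so the image of $\mathcal K$ has positive measure. It contains a compact set $\mathcal C$ of positive measure lying in some $\DC_\gamma$. By Lemma~\ref{hull}, every $\rho\in\mathcal C$ is within $CK^k$ of $p/q$, and $(K,\rho)$ is in the sliding phase with a hull function $h_\rho$.

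Put $V_\rho=2+Kf'(2\pi h_\rho)$. For fixed $K$, the map $Z^u$ is a fixed holomorphic map. The formula for $h_\rho$ and Proposition~\ref{kam} therefore show that the $V_\rho$ are uniformly bounded on a common strip and Lipschitz in $\rho$. By Corollary~\ref{interval}, the spectrum of $\tH$ meets $\II$. By Proposition~\ref{positive}, its Lyapunov exponent on $\II$ is at least $c\sqrt\nu\asymp K^{1+k/4}$. Hence Proposition~\ref{localization} applies.

Let $\mathcal C_K$ be the set of $\rho\in\mathcal C$ for which the conclusion of that proposition holds for almost every $\theta$. It has full measure in $\mathcal C$. Since $H$ is conjugate to $4-\tH$ by multiplication with $(-1)^n$, all the assertions hold with $\mathcal J_K=4-\II$. The location of $\mathcal J_K$ follows from the formula for $E_0$ in Lemma~\ref{coords}. Theorem~\ref{main} is the case $f=\sin$, $k=q$.
\end{proof}

\begin{corollary}[Coexistence of propagating and localized phonons]\label{coexist}
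Let $f$ be as in Theorem~\ref{general}, and let $U\subset\R$ be a nonempty open interval. For every sufficiently small $K>0$ there is a set of $\rho\in U$ of positive measure with the following property. The pair $(K,\rho)$ is in the sliding phase and, for almost every $\theta$, the operator $H(K,\rho,\theta)$ has both nonempty absolutely continuous spectrum and infinitely many exponentially decaying eigenvectors.
\end{corollary}
\begin{proof}
Choose an admissible $p/q\in U$. For small $K$ we have $\mathcal C_K\subset U$. The spectrum of an ergodic Schr\"odinger operator has no isolated points, so its intersection with $\mathcal J_K$ is infinite. By Theorem~\ref{general}, the eigenvalues are dense in this intersection for almost every $\theta$. The configurations lie on an analytic invariant graph with Diophantine rotation number, so the main theorem of \cite{AKL20} provides the absolutely continuous component.
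\end{proof}

\paragraph{Relation to the Aubry transition.}
Each of these eigenvectors gives an exponentially localized, time-periodic solution $\psi_n\cos(\sqrt E\,t)$ of the linearized equations of motion. The same chain has the bounded zero-frequency mode $h'(\theta+n\rho)$, which expresses that it slides at no cost in energy. Thus the localization of phonons and the pinning of the chain are different transitions, and the first can occur without the second. We do not know whether the standard chain with golden mean spacing has purely absolutely continuous phonon spectrum throughout its sliding phase.

\end{document}
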